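\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\detp}{\det\nolimits_+}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inte}{int}

\begin{document}

\title{From Knothe's transport to Monge's map: regularity between convex bodies in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Like the Knothe-Rosenblatt rearrangement, the \emph{monotone solution of Monge's problem} is a limit of optimal maps for degenerating costs and is made of one-dimensional rearrangements. Its lines, the transport rays, are however unknown, and its continuity has been established only in the plane. We consider two disjoint convex bodies of $\R^d$ carrying positive Lipschitz densities, one of which is log-concave. We prove, in every dimension, that the monotone map is a locally H\"older homeomorphism between their interiors once the endpoints of the rays are removed. This covers Monge's original setting of two homogeneous convex solids. The proof rests on a hidden convexity of the nonlocal equation which expresses the balance of mass along the rays.
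\end{abstract}

\section{Introduction}

Let $f$ and $g$ be probability densities on $\R^d$, $d\ge2$, with supports $\Omega_0$ and $\Omega_1$. One can transport $f$ onto $g$ by cutting space into lines and rearranging the mass monotonically, line by line. There are two classical maps of this kind, and this article is about the regularity of the second one.

\smallskip

\textbf{The Knothe-Rosenblatt transport.} This map rearranges the coordinates one after the other. Carlier, Galichon and Santambrogio \cite{CGS} obtained it as the limit of the optimal maps for quadratic costs whose weights have different orders of magnitude. The leading term of the cost fixes a fibration, and the following terms select monotone rearrangements in the fibres. Since the fibres are known in advance, the map is explicit. For positive continuous densities on convex bodies, its interior continuity can be read from the formula.

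\smallskip

\textbf{Monge's problem and the monotone map.} The same selection takes place for the cost $|X-Y|+\ve|X-Y|^2$ as $\ve\to0$. The leading term is Monge's problem
\begin{equation}\label{monge}
\inf_{S\,:\,S\sharp f=g}\int|X-S(X)|\,f(X)\,dX .
\end{equation}
Let $U$ be a Kantorovich potential, that is, a $1$-Lipschitz function maximizing $\int U(g-f)$. A \emph{ray} is a segment $[X,Y]$ which is maximal among those with $X\in\Omega_0$, $Y\in\Omega_1$ and $U(Y)-U(X)=|Y-X|$. The solutions of (\ref{monge}) are the transport maps which move mass along rays. The quadratic term selects the one which is nondecreasing on each ray, the \emph{monotone map} $T$. All solutions have the same \emph{transport density} $\sigma\ge0$, which satisfies $\mathrm{div}(\sigma\nabla U)=f-g$. These facts can be found in \cite{EG,CFM,TW,FM} and \cite[Chapters 3 and 4]{San}.

\smallskip

\textbf{The regularity problem.} For the quadratic cost, Caffarelli's theory \cite{Caf} gives regularity between convex sets in every dimension. Much less is known for Monge's cost. Fragal\`a, Gelli and Pratelli \cite{FGP} treated continuous positive densities on disjoint convex sets of the plane: $T$ is continuous away from the endpoints of the rays, and $\sigma$ is continuous. A further planar continuity theorem is due to Li, Santambrogio and Wang \cite{LSW2}. Counterexamples to stronger forms of regularity are given in \cite{LSW1,CI,Dw}, where the general problem is discussed. We work in any dimension, under two assumptions.

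\smallskip

\textbf{Assumption \textit{(H-domains)}:} $\Omega_0$ and $\Omega_1$ are disjoint compact convex sets with nonempty interiors, and $f$ and $g$ are positive and Lipschitz on $\Omega_0$ and $\Omega_1$ respectively.

\smallskip

\textbf{Assumption \textit{(H-source)}:} $f$ is log-concave.

\smallskip

The problem is symmetric, so one may assume instead that $g$ is log-concave. No smoothness of the boundaries is required. We prove that $U$ is $C^{2,\alpha}$ near \emph{every} inner point of \emph{every} ray which enters the interior of one of the bodies. It follows that $T$ is H\"older continuous away from the endpoints of the rays. The planar theorem of \cite{FGP} does not need \textit{(H-source)}; we do not know whether this assumption can be removed when $d\ge3$.

\smallskip

\textbf{An example.} The following computation shows what changes when $d\ge3$. Take a ray parametrized by $t\in[-2,2]$, with $f=1$ on $[-2,-1]$ and $g=1$ on $[1,2]$. A thin tube of rays around it has cross-section proportional to $\det(I+tK)$, where $K$ is the transversal Hessian of $U$ at $t=0$. If $s_k$ denotes the $k$-th elementary symmetric function of the eigenvalues, the balance of mass in the tube reads
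\[
\int_1^2\big[\det(I+tK)-\det(I-tK)\big]dt=3s_1(K)+\tfrac{15}2s_3(K)+21s_5(K)+\dots=0 .
\]
In the plane this determines $K$. For $d=3$ every $K=\mathrm{diag}(\kappa,-\kappa)$ is a solution, and the rearrangement on the ray depends on $\kappa$. Continuity of $T$ thus calls for $C^2$ regularity in a fully nonlinear elliptic equation, whose operator is in general neither convex nor concave. There are two more difficulties. A ray stops when it meets another one, so the limits of integration are nonlocal functions of $U$. Moreover, the equation degenerates on rays which barely enter the two bodies.

\smallskip

\textbf{The method.} Our main observation is that the equation, including its nonlocal dependence on the initial point of the ray, becomes convex when it is written near the \emph{far end} of the ray. This follows from an inequality of Busemann and Ball \cite{Bus,Ball} and from Gauss quadrature. We use this convexity to show that in a blow-up all rays enter both bodies to a definite depth, then that no ray stops early in the target, and finally that some blow-up is quadratic. The use of convex envelopes as supersolutions goes back to Alvarez, Lasry and Lions \cite{ALL}, and that of multi-point maximum principles to Korevaar \cite{Kor}. The passage from a quadratic blow-up to regularity is an improvement of flatness in the spirit of Savin \cite{Sav}; see \cite{DPF} for such arguments with nondegenerate costs.

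\smallskip

\textbf{Organization of the paper.} Section \ref{s2} states the main theorem, describes the blow-ups and reduces the theorem to two results. The first one, proved in section \ref{s3}, is that flatness implies regularity. The second one, proved in section \ref{s4}, is the existence of a quadratic blow-up.

\section{The monotone map and its blow-ups}\label{s2}

Call a ray \emph{proper} if it meets $\inte\Omega_0\cup\inte\Omega_1$. Let $\cT$ be the union of the proper rays, without their endpoints. Let $Z_i$ be the set of endpoints of rays lying in $\inte\Omega_i$.

\begin{thm}\label{main}
Assume (H-domains) and (H-source), and let $0<\alpha<1$.
\begin{itemize}
\item[(i)] The set $\cT$ is open and $U\in C^{2,\alpha}_{loc}(\cT)$. On $\cT$, the density $\sigma$ is positive and locally $C^\alpha$.
\item[(ii)] The sets $Z_i$ are relatively closed and negligible. The map $T$ is a homeomorphism from $\inte\Omega_0\setminus Z_0$ onto $\inte\Omega_1\setminus Z_1$, and both $T$ and $T^{-1}$ are locally $C^\alpha$.
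\item[(iii)] If one of the two bodies is strictly convex, $\sigma$ is continuous on $\R^d$.
\end{itemize}
\end{thm}

The endpoints have to be set aside. If two rays start at the same interior point, the limits of $T$ along them are the two distinct points where they enter $\Omega_1$. The proof of the theorem comes at the end of the section, after some preparation.

\smallskip

\textbf{The equation of the rays.} Write $d=n+1$. We choose coordinates with $\Omega_0\subset\{X_d<0\}$ and $\Omega_1\subset\{X_d>0\}$, and identify $\{X_d=0\}$ with $\R^n$. For $\xi\in\R^n$ with $|\xi|<1$, put
\[
e_\xi=(\xi,\sqrt{1-|\xi|^2}),\qquad G_\xi=I-\xi\otimes\xi .
\]
We set $\detp M=\det M$ if $M\ge0$, and $\detp M=0$ otherwise. This function is nondecreasing and log-concave. In matrix inequalities, numbers stand for multiples of $I$.

We use the following standard facts \cite{EG,CFM,FM}. Every point of $\Omega_0\cup\Omega_1$ lies on a ray, and almost every point lies on only one. At an inner point of a ray, $U$ is differentiable and $\nabla U$ is the direction of the ray. A limit of rays is contained in a ray. The rays cross $\R^n$ in a compact set $E$. The ray through $x\in E$ has direction $e(x)=e_{p(x)}$, where $p$ is Lipschitz and $|p|\le1-c$. We write this ray as $x+te(x)$, $t_-(x)\le t\le t_+(x)$, and we put $u=U|_E$.

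Let $\Delta(X,X')=|X'-X|^2-(U(X')-U(X))^2$. For a unit vector $e$,
\begin{multline}\label{id}
|X'-X-te|^2-(U(X')-U(X)-t)^2\\
=\Delta(X,X')+2t\big(U(X')-U(X)-e\cdot(X'-X)\big).
\end{multline}
This quantity is nonnegative if $U(X+te)=U(X)+t$. Taking $t=\pm c$ gives $|u(y)-u(x)-p(x)\cdot(y-x)|\le C\Delta(x,y)$ on $E$. Since $|p|\le1-c$, it follows that $\Delta(x,y)\ge c|y-x|^2$. By Whitney's theorem, $u$ is the restriction of a $C^{1,1}$ function whose gradient on $E$ is $p$. For $x\ne y$ in $E$ define
\[
q(x,\xi;y)=\frac{2\big(u(y)-u(x)-\xi\cdot(y-x)\big)}{\Delta(x,y)},\qquad q(x;y)=q(x,p(x);y).
\]
We have $U(X)=\min_E(u+|X-\cdot|)$ on $\Omega_1$ and $U(X)=\max_E(u-|X-\cdot|)$ on $\Omega_0$. Hence, by (\ref{id}), whenever $x+te_\xi\in\Omega_0\cup\Omega_1$,
\begin{equation}\label{crit}
U(x+te_\xi)=u(x)+t\iff 1+t\,q(x,\xi;y)\ge0\ \text{ for all }y\in E\setminus\{x\}.
\end{equation}
Let $\cI(x)$ be the interval of those $t$ for which $1+tq(x;\cdot)\ge0$.

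Almost every $x\in E$ is a density point at which $p$ has a derivative $K(x)$ and $u$ has the corresponding second order expansion. The Jacobian of $(x,t)\mapsto x+te(x)$ is then, up to a factor independent of $t$,
\[
J(x,t)=\det(G_{p(x)}+tK(x)),
\]
and the matrix is nonnegative for $t\in\cI(x)$. Every Borel family of rays has the same mass for $f$ and for $g$. So the area formula gives, for almost every $x\in E$,
\begin{equation}\label{bal}
\int_{\cI(x)}(g-f)(x+te(x))\,J(x,t)\,dt=0 .
\end{equation}
We call a point with all these properties, and its ray, \emph{good}. On a good ray, $T(x+te)=x+se$, where $s$ and $\sigma$ are given by
\begin{equation}\label{formulas}
\int_{t_-}^tfJ=\int_0^sgJ,\qquad \sigma(x+te)=\frac1{J(x,t)}\int_{t_-}^t(f-g)J .
\end{equation}
The function $J^{1/n}$ is bounded and concave on $[t_-,t_+]$, and $J(x,0)\ge c$. Therefore (\ref{bal}) gives, for the lengths cut on a good ray $R$,
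\begin{equation}\label{lengths}
|R\cap\Omega_0|^{n+1}\le C|R\cap\Omega_1|,\qquad |R\cap\Omega_1|^{n+1}\le C|R\cap\Omega_0| .
\end{equation}

\begin{lem}\label{proper}
A proper ray meets the interiors of both bodies.
\end{lem}

\begin{proof}
By symmetry, let $X\in\inte\Omega_0$ be an inner point of a ray $R$ with direction $e$. Let $X_k\to X$ lie on good rays $R_k$ with directions $e_k$. By (\ref{lengths}), $|R_k\cap\Omega_1|\ge c$, so $R\cap\Omega_1$ has positive length. If $R$ misses $\inte\Omega_1$, it therefore lies in a supporting hyperplane of $\Omega_1$. Let $\nu$ be the outer unit normal, and choose $X_k=X+r_k\nu+O(r_k^3)$ with $r_k\downarrow0$.

Let $L$ and $L_k$ be the distances from $X$ and $X_k$ to the terminal points of their rays, and put $t=\min(L,L_k)$. Then $L_k\le t+o(1)$. Adding (\ref{id}) for the two rays gives $|X_k-X|^2+t(e_k-e)\cdot(X_k-X)\ge0$, so that $e_k\cdot\nu\ge-r_k/t-O(r_k^2)$. For large $k$, the point $X_k+(L_k-c)e_k$ of $\Omega_1$ is then on the wrong side of the hyperplane.
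\end{proof}

\textbf{Blow-ups.} Fix a proper ray, through $x_0\in E$, with direction $e_0$. It lies in $\Omega_0$ for $t\in[t_-,t']$ and in $\Omega_1$ for $t\in[t'',t_+]$, where $t_-<t'<0<t''<t_+$. When dealing with blow-ups, we give $\R^n$ the scalar product $G_{p(x_0)}$. On $E_r=(E-x_0)/r$ define
\[
u_r(x)=r^{-2}\big(u(x_0+rx)-u(x_0)-r\,du(x_0)x\big),
\]
and let $p_r$ be its gradient. The maps $p_r$ are uniformly Lipschitz. Along subsequences $r\to0$, the graphs of $(u_r,p_r)$ thus converge, locally in the Hausdorff sense, to the graph of a pair $(u_\infty,p_\infty)$ over a closed set $E_\infty$. We call this limit a \emph{blow-up}. By (\ref{crit}),
\[
-\frac{|x|^2}{2t_+}\le u_\infty(x)\le\frac{|x|^2}{2|t_-|}.
\]

We write $\cH_tw(z)$ for the infimum over $x$ of $w(x)+|z-x|^2/2t$ if $t>0$, and for the supremum if $t<0$; also $\cH_0w=w$. Put $w_t=\cH_tu_\infty$ for $t_-<t<t_+$. Each $x\in E_\infty$ carries the line $t\mapsto x+tp_\infty(x)$. We say that this line is \emph{alive} at time $t$ if $x$ realizes the extremum which defines $w_t(x+tp_\infty(x))$.

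It is convenient to use the \emph{normalized time} $(t-t')/(t''-t')$, and to multiply all potentials by $t''-t'$. The source then occupies an interval $[-a,0]$ and the target an interval $[1,b]$. We write $f(t)$ and $g(t)$ for the densities along the fixed ray, extended by zero. Let $v$ be the potential at normalized time $0$, that is, $v=(t''-t')w_{t'}$. Let $\cS$ be the set of functions $v$ given by all the blow-ups at $x_0$. It is compact for local uniform convergence, and invariant under the dilations $v\mapsto\rho^{-2}v(\rho\,\cdot)$.

A paraboloid of \emph{opening} $\Lambda$ is a polynomial with Hessian $\Lambda I$. For $v\in\cS$ we define two nonlocal quantities; in both, touching is meant on the whole of $\R^n$.
\begin{itemize}
\item $\Lambda(x)\le+\infty$ is the least opening of a paraboloid touching $v$ from above at $x$.
\item $\ell(x)$ is the largest $\ell\le b$ such that a paraboloid of opening $-1/\ell$ touches $v$ from below at $x$.
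\end{itemize}
The first is lower semicontinuous and the second is upper semicontinuous. Set
\begin{align*}
\cA(K,\Lambda)&=\int_{-a}^0f(t)\detp(I+tK)\,\mathbf 1_{\{1+t\Lambda\ge0\}}\,dt,\\
\cB_\ell(K)&=\int_1^\ell g(t)\detp(I+tK)\,dt .
\end{align*}
The difference $\cB_\ell(K)-\cA(K,\Lambda)$ is nondecreasing in $K$, $\Lambda$ and $\ell$. For a number or a symmetric matrix $M$, let $M^{[t]}=M(I+tM)^{-1}$. This is how $\cH_t$ acts on Hessians.

\begin{lem}\label{blow}
Every $v\in\cS$ has the following properties.
\begin{itemize}
\item[(i)] The function $v+|x|^2/2$ is convex, and $-|x|^2/2b\le v\le|x|^2/2a$.
\item[(ii)] For almost every $x$, we have $\cB_{\ell(x)}(D^2v(x))=\cA(D^2v(x),\Lambda(x))$.
\item[(iii)] Let $1<\ell<b$. For almost every $z$, the infimum defining $\cH_\ell v(z)$ is attained at a unique point $x$, and $D^2\cH_\ell v(z)=K^{[\ell]}$ for a matrix $K$ with
\[
-1/\ell<K\le\Lambda(x)<\infty,\qquad \cB_\ell(K)\le\cA(K,\Lambda(x)).
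\]
\end{itemize}
\end{lem}

\begin{proof}
We start in the original time. Fix $t\in(t'',t_+)$ and $z\in\R^n$. For small $r$, the point $X_r=x_0+rz+te_0$ is in $\Omega_1$. A ray through it crosses $\R^n$ at a minimizer $x_r$ of $u+|X_r-\cdot|$. Since $1+tq(x_0;\cdot)\ge c$, the function $u+|X_0-\cdot|$ exceeds its value at $x_0$ by at least $c|\cdot-x_0|^2$. Also, $|X_r-\cdot|-|X_0-\cdot|$ is $Cr$-Lipschitz on $\R^n$. Hence $|x_r-x_0|\le Cr$. Expanding the distance to second order, we get
\[
r^{-2}\big(U(X_r)-u(x_0)-t-r\,du(x_0)z\big)\to w_t(z).
\]
Moreover, every limit of $(x_r-x_0)/r$ carries a line which is alive and passes through $z$ at time $t$. The same holds for $t\in(t_-,t')$.

So the lines which are alive cover $\R^n$ at these times and, by passing to the limit, at the times $t'$ and $t''$. All lines are alive on $[t',t'']$, because every ray crosses the gap between the bodies. Since $U$ is $1$-Lipschitz,
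\[
w_t(z)-w_s(z')\le\frac{|z-z'|^2}{2(t-s)}\qquad(t_-<s\le t',\ t''\le t<t_+),
\]
with equality along a line which is alive at both times. In normalized time, this says that the potential at time $t\in[1,b)$ is $\cH_tv$, and that $v=\cH_{-1}\cH_1v$. The potential at time $t\in(-a,0)$ is $\cH_tv$ by the semigroup property. This gives (i). It also shows that, if $v$ is differentiable at $x$, the line through $x$ at time $0$ is alive at $t\in[1,b)$ exactly when $t\le\ell(x)$, and at $t\in(-a,0)$ exactly when $1+t\Lambda(x)\ge0$.

Next we pass to the limit in the balance of mass, again in the original time. Let $x(X)$ be the crossing point of the ray through $X$. For $\chi\in C_c(\R^n)$,
\[
\int\chi\Big(\frac{x(X)-x_0}r\Big)(g-f)(X)\,dX=0 .
\]
In the variables $(z,t)$ the integrand is bounded, with uniformly bounded support. If $t$ is outside $[t_-,t']\cup[t'',t_+]$, it tends to $0$, because a limit of rays is contained in a ray. If $t$ is in the interior of this set and $w_t$ is differentiable at $z$, the extremal point for $w_t(z)$ is unique, and $(x(X_r)-x_0)/r$ converges to it. Dominated convergence and the area formula give, for almost every $x\in E_\infty$,
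\begin{equation}\label{limbal}
\int_{\{t\,:\,\text{the line of $x$ is alive}\}}(g-f)(x_0+te_0)\det(I+tDp_\infty(x))\,dt=0 .
\end{equation}

Fix a time $s$ at which the lines alive cover $\R^n$. The map $x\mapsto x+sp_\infty(x)$ is Lipschitz, so it sends null sets and its critical set to null sets. Hence almost every $z$ is the image of a noncritical point $x$ which satisfies (\ref{limbal}) and is a density point of the set of lines alive at time $s$. On that set, $p_\infty(x)$ is a generalized gradient of the semiconvex or semiconcave function $w_s$ at $x+sp_\infty(x)$. By Alexandrov's theorem and the chain rule,
\[
I+tDp_\infty(x)=\big(I+(t-s)D^2w_s(z)\big)\big(I+sDp_\infty(x)\big).
\]
Taking for $s$ the normalized time $0$ gives (ii).

Now take for $s$ the normalized time $\ell$. The line carries positive mass in the target, so by (\ref{limbal}) it is alive at some negative normalized time. Thus $\Lambda$ is finite at its position at time $0$, and its Jacobian does not vanish between the times $0$ and $\ell$. We may therefore define $K=(D^2\cH_\ell v(z))^{[-\ell]}$. Applying $\cH_\ell$ to the upper paraboloid shows that $K\le\Lambda$, and (\ref{limbal}) gives the inequality in (iii).
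\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let the ray of $x_0$ be proper. By Theorem \ref{liou} below, some blow-up at $x_0$ is a quadratic form on $\R^n$. By Theorem \ref{flat}, applied at $x_1=0$, the set $E$ contains a neighbourhood of $x_0$ on which $u$ is $C^{2,\alpha}$.

By Taylor's formula, $q(x;x+h)$ is $C^\alpha$ in $x$ near $x_0$, uniformly for small $h$. For $y$ away from $x_0$, $q(x;y)$ is uniformly Lipschitz in $x$. So $\sup_yq(x;y)$ and $\inf_yq(x;y)$ are $C^\alpha$. The times at which a line through the interior of a convex body enters and leaves it are locally Lipschitz functions of the line. By (\ref{crit}), $t_\pm$ are therefore $C^\alpha$ near $x_0$, and the neighbouring rays are proper.

On $\{t_-(x)<t<t_+(x)\}$, the map $(x,t)\mapsto x+te(x)$ is injective and $C^{1,\alpha}$, with nonzero Jacobian. Hence $\cT$ is open and $\nabla U$ is locally $C^{1,\alpha}$ on it. By continuity, (\ref{bal}) holds on every proper ray. The assertions on $T$, $T^{-1}$ and $\sigma$ in (i) and (ii) now follow from (\ref{formulas}). The set $Z_i=\inte\Omega_i\setminus\cT$ is relatively closed. It is negligible because it lies in a Lipschitz image of the graph of $t_-$ or $t_+$.

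For (iii), set $\sigma=0$ outside $\cT$. By (\ref{formulas}) and the concavity of $J^{1/n}$, for $t\le0$ the value $\sigma(x+te)$ is at most $C$ times the length of the preceding part of the ray in $\Omega_0$. For $t\ge0$, it is at most $C$ times the length of the following part in $\Omega_1$. Let $X_k\in\cT$ tend to $X\notin\cT$. Up to a subsequence, their rays $R_k$ converge to a part of a ray $R$. If $R$ is proper, $X$ is one of its endpoints, and $\sigma(X_k)\to0$. Otherwise $R$ meets the strictly convex body in a single point. By (\ref{lengths}), both lengths $|R_k\cap\Omega_i|$ then tend to $0$, and again $\sigma(X_k)\to0$.
\end{proof}

\section{From flatness to regularity}\label{s3}

In this section we show that $u$ is regular where it is close to a quadratic polynomial. The nonlocal terms turn out to be of lower order. Indeed, a distant ray imposes an almost constant stopping time, and a nearby ray can stop a given one only where the Jacobian is small.

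Fix $\alpha\in(0,1)$ and put $W(\rho)=1+\Gamma\rho^2(\rho^\alpha-1)_+$, where $\Gamma\ge1$ will be chosen in Lemma \ref{improve}. Let $x\in E$, let $Q$ be a quadratic polynomial and let $\xi=\nabla Q(x)$. We say that $u$ is \emph{$(\delta,\ve)$-flat at $(x,r)$}, with polynomial $Q$, if the following two conditions hold.
\begin{itemize}
\item[(F1)] We have $r^\alpha\le\ve$, $|\xi-p(x)|\le r$, and $|u(y)-Q(y)|\le\ve r^2W(|y-x|/r)$ for all $y\in E$.
\item[(F2)] There are $t_0<0<t_1$ such that, for $i=0,1$, the ball of radius $\delta$ around $x+t_ie_\xi$ lies in $\Omega_i$, and
\[
G_\xi+t_iD^2Q\ge\delta G_\xi,\qquad 1+t_i\,q(x,\xi;y)\ge\delta\quad(y\in E,\ |y-x|\ge r).
\]
\end{itemize}
In this situation we translate $x$ to the origin, write $G=G_\xi$ and $K_0=D^2Q$, and define
\begin{gather*}
\cI_Q=\{t:\ 1+tq(0,\xi;y)\ge0\text{ for all }y\in E\setminus B_r\},\\
F(M)=\int_{\cI_Q}(g-f)(te_\xi)\detp(G+tM)\,dt .
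\end{gather*}
The gradient $F'(M)$ is the integral of $t(g-f)\,\mathrm{cof}(G+tM)$ over the part of $\cI_Q$ where $G+tM>0$. So it is bounded and Lipschitz on bounded sets, uniformly. Since $t(g-f)\ge0$, condition (F2) gives $c\le F'(K_0)\le C$, with constants depending on $\delta$ but not on $\Gamma$.

\begin{lem}\label{touch}
Let $u$ be $(\delta,\ve)$-flat at $(0,r)$. Let $\varphi=Q+\eta r^2w(\cdot/r)$, with $\eta\ge\ve$ and $\|w\|_{C^2(B_1)}\le M$. Suppose that $u-\varphi$ attains its minimum over $E\cap\overline B_r$ at a point $x\in B_{r/2}$.
\begin{itemize}
\item[(i)] If $\eta$ is small in terms of $\delta,\Gamma,M$, then $p(x)=\nabla\varphi(x)$.
\item[(ii)] Suppose that $\eta=\ve$ and that $x$ is good. If $|X|\le M$ and $K_0+\ve X\le K(x)$, then $F(K_0+\ve X)\le o(\ve)$ as $\ve\to0$, uniformly for fixed $\delta,\Gamma,M$.
\end{itemize}
The same holds at a maximum, with the inequalities on $K_0+\ve X$ and $F$ reversed.
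\end{lem}

\begin{proof}
For $y\in E\setminus\{x\}$, put $\rho=\max(1,|y|/r)$, $h=y-x$ and $q_\varphi(y)=q(x,\nabla\varphi(x);y)$. Let $k(h)=(K_0h\cdot h)/(Gh\cdot h)$. The vectors $p(x)$, $\xi$ and $\nabla\varphi(x)$ differ by $O(r)$. Hence $\Delta(x,y)=Gh\cdot h+O(r\rho|h|^2)$, and we note that $r\rho\le C(r\rho)^\alpha\le C\ve\rho^\alpha$. Using the minimum property if $|y|\le r$, and (F1) otherwise, we obtain
\begin{equation}\label{q1}
q_\varphi(y)\ge k(h)-C\eta\rho^\alpha .
\end{equation}
For $|y|\ge r$ we also have
\begin{equation}\label{q2}
|q(0,\xi;y)-k(y)|\le C\ve\rho^\alpha,\qquad|q_\varphi(y)-q(0,\xi;y)|\le C/\rho .
\end{equation}
The second bound holds because the numerators and the denominators differ by $O(r|y|)$.

By (F2), (\ref{q1}) and (\ref{q2}), we have $1+t_1q_\varphi\ge\delta-C\min(\eta\rho^\alpha,1/\rho)$, which is positive for small $\eta$. By (\ref{crit}), $U$ increases at unit rate from $x$ in the direction $e_{\nabla\varphi(x)}$. This proves (i).

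For (ii), note that now $q_\varphi=q(x;\cdot)$. Replacing $K(x)$ by $K_0+\ve X$, and $\det$ by $\detp$, can only decrease the integral (\ref{bal}). Replacing $x$ and $p(x)$ by $0$ and $\xi$ in the integrand changes the integral by $O(r)=o(\ve)$. It remains to replace $\cI(x)$ by $\cI_Q$. This can increase the integral only through the positive times in $\cI_Q\setminus\cI(x)$ and the negative times in $\cI(x)\setminus\cI_Q$. Only times with $c\le|t|\le C$ matter.

For the positive times, let $\bar t=\sup\cI(x)$ and choose $y$ with $1+\bar tq_\varphi(y)\le r$. By (\ref{q1}), $1+\bar tk(h)\le C\ve\rho^\alpha$. Therefore
\[
\detp\big(G+t(K_0+\ve X)\big)\le C\big(C\ve\rho^\alpha-(t-\bar t)\big)_+\qquad(t\ge\bar t).
\]
If $\rho>1$, (\ref{q2}) also shows that the times concerned satisfy $t-\bar t\le C/\rho$. Their contribution is thus at most
\[
C\ve\rho^\alpha\min(\ve\rho^\alpha,1/\rho)\le C\ve^{1+\frac{1-\alpha}{1+\alpha}} .
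\]
For the negative times, let $\bar t=\inf\cI_Q$ and choose $y$ with $|y|\ge r$ and $1+\bar tq(0,\xi;y)\le r$. The two bounds in (\ref{q2}) give the same estimate. The case of a maximum follows by exchanging source and target.
\end{proof}

\begin{lem}\label{improve}
For every $\delta>0$ there are $\theta\in(0,1)$ and constants $\Gamma,\ve_0,C$ with the following property. Let $u$ be $(\delta',\ve)$-flat at $(x,r)$ with polynomial $Q$, where $\delta'\ge\delta$ and $\ve\le\ve_0$. Then $u$ is $(\delta'-C\ve,\theta^\alpha\ve)$-flat at $(x,\theta r)$, with a polynomial $Q'$ such that $|Q'-Q|\le C\ve r^2$ on $B_r(x)$. Moreover, every point of $B_{r/8}(x)$ is within $r/100$ of $E$.
\end{lem}

\begin{proof}
We argue by compactness. Take a sequence of flat configurations with $\ve=\ve_k\to0$, each translated to $x=0$. It suffices to prove the conclusion along a subsequence, with $\theta,\Gamma,C$ depending only on $\delta$. On $E_k=E/r$, put
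\[
v_k(y)=\frac{(u-Q)(ry)}{\ve r^2},\qquad \pi_k(y)=\frac{(p-\nabla Q)(ry)}r=\ve\nabla v_k(y).
\]
Thus $|v_k|\le1$ on $E_k\cap\overline B_1$. We may assume that the graphs of the $\pi_k$ converge to that of a Lipschitz map $\pi$ on a closed set $E'$.

\smallskip
\emph{Step 1: the sets $E_k$ fill $B_{1/8}$.} Fix a small $\eta$. For $z\in B_{1/8}$, minimize $\ve v_k+\eta|\cdot-z|^2$ over $E_k\cap\overline B_1$. Since $0\in E_k$, a minimizer $y$ lies in $B_{1/2}$, and Lemma \ref{touch}(i) gives $z=y+\pi_k(y)/2\eta$. So the image of $E'$ under $y\mapsto y+\pi(y)/2\eta$ contains $B_{1/8}$. On the other hand, $\ve v_k\to0$, and the $C^{1,1}$ bound on $u$ gives $|\pi(y)\cdot(y'-y)|\le C|y'-y|^2$ on $E'$. Hence $\pi=0$ at the density points of $E'$. It follows that $B_{1/8}\subset E'$ and that $\pi=0$ there. This proves the last assertion, and also that $|p(0)-\xi|=o(r)$.

\smallskip
\emph{Step 2: the limit equation.} When a small linear function is added to a test function, its slope is a Lipschitz function of the contact point, by Lemma \ref{touch}(i). The contact points so obtained have positive measure, so we can always arrange that they are good. Lemma \ref{touch}(ii), with the test functions $\mp32|y|^2$, gives $|F(K_0)|\le C\ve+o(\ve)$. We may thus assume that $F(K_0)/\ve\to c_0$ and $F'(K_0)\to L$, with bounds on $c_0$, $L$ and $L^{-1}$ independent of $\Gamma$. At a good lower contact point $y$, the lemma now reads
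\begin{equation}\label{lin}
\tr(LX)+c_0\le o(1)\quad\text{for bounded }X\le D^2v_k(y).
\end{equation}
Let $v_*\le v^*$ be the lower and upper half-relaxed limits of $v_k$ in $B_{1/8}$. By (\ref{lin}) and its counterpart at maxima, they are respectively a viscosity supersolution and a viscosity subsolution of $\tr(LD^2v)+c_0=0$.

\smallskip
\emph{Step 3: $v_*=v^*$ in $B_{1/10}$.} For $N$ large and $z\in B_{1/10}$, minimize $v_k(y)+\frac N2L^{-1}(y-z)\cdot(y-z)$ over $E_k\cap\overline B_1$. A minimizer satisfies $|y-z|\le CN^{-1/2}$ and $z=y+L\nabla v_k(y)/N$. If it is good, then $D^2v_k(y)\ge-NL^{-1}$. Applying (\ref{lin}) to this Hessian with its large eigenvalues truncated, we see that it is bounded in terms of $N$. Applying (\ref{lin}) again gives $\tr(LD^2v_k(y))\le C$. By the arithmetic-geometric mean inequality, the Jacobian of $y\mapsto z$ is at most $(1+C/N)^n$.

The minimizers therefore cover $B_{1/10}$ up to a set of measure $CN^{-1/2}$. The same is true of the corresponding upper contact points. If $y$ belongs to both sets for infinitely many $k$, then $|v_k(y')-v_k(y)|\le CN|y'-y|$ along these $k$. To make this independent of $k$, pass to a subsequence along which, for each integer $N$, the intersections of the two compact contact sets converge in the Hausdorff sense, together with the values of $v_k$ on them. The limit set covers $B_{1/10}$ up to measure $CN^{-1/2}$, and the same Lipschitz bound gives $v_*=v^*$ on it. So $v^*-v_*$ vanishes almost everywhere. It is a nonnegative subsolution of $\tr(LD^2v)=0$, hence it vanishes everywhere by the mean value inequality.

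\smallskip
\emph{Step 4: conclusion.} On $B_{1/20}$, the $v_k$ converge uniformly to a solution $v$ with $|v|\le1$. Its second order Taylor polynomial $P$ at $0$ has coefficients bounded by a constant $C_1=C_1(\delta)$, and $|v-P|\le C_1|y|^3$. Choose $\theta<1/40$ with $C_1(2\theta)^3\le\theta^{2+\alpha}/2$. For large $k$, the inequality
\[
|v_k-P|\le\theta^{2+\alpha}W(|y|/\theta)=\theta^{2+\alpha}+\Gamma|y|^2(|y|^\alpha-\theta^\alpha)_+
\]
then holds for $|y|\le2\theta$. For $|y|\ge2\theta$, we have $|y|^\alpha-\theta^\alpha\ge(|y|^\alpha-1)_++c(\theta)$. There the inequality follows from (F1), if $\Gamma$ is chosen large in terms of $\theta$ and $C_1$.

With Step 1, this gives (F1) at scale $\theta r$ for $Q'=Q+\ve r^2P(\cdot/r)$. As for (F2), the Hessian changes by $O(\ve)$ and $\xi$ by $O(\ve r)$. So the quotient $q$ changes by $O(\ve)$ for $|y|\ge r$, and it equals $k(y)+O(\ve)$ for $\theta r\le|y|\le r$.
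\end{proof}

\begin{thm}\label{flat}
Let $u_\infty$ be a blow-up at $x_0$ with $E_\infty=\R^n$. Suppose that $u_\infty$ has a second order expansion at $x_1$, and that the line of $x_1$ is alive at some time in $(t_-,t')$ and at some time in $(t'',t_+)$. Then there are a ball $B$ centred at $x_1$ and a constant $C$ such that $B\subset E_r$ and $\|u_r\|_{C^{2,\alpha}(B)}\le C$, whenever $r$ is small and $(u_r,p_r)$ is close enough to $(u_\infty,p_\infty)$.
\end{thm}

\begin{proof}
Choose $x\in E$ with $(x-x_0)/r$ close to $x_1$. Let $Q$ have value $u(x)$ and gradient $p(x)$ at $x$, and Hessian $D^2u_\infty(x_1)$. We check flatness at $(x,sr)$, for a small fixed $s$.

Take $t_0\in(t_-,t')$ and $t_1\in(t'',t_+)$ in the interior of the interval on which the line of $x_1$ is alive. Then (F2) holds with a constant $3\delta>0$ independent of $s$. Indeed, for $|y-x_0|\ge Cr$ we use $q(x;y)=q(x_0;y)+O(r/|y-x_0|)$, and for the remaining $y$ we use the closeness to $u_\infty$. Now let $\ve>0$. Since $|u-Q|\le C|y-x|^2$ on $E$, the bound in (F1) is automatic when $|y-x|\ge C(\ve)sr$. For the other $y$, it follows from the expansion at $x_1$, provided that $s$ is small and then $u_r$ is close to $u_\infty$.

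The same polynomial shows that $u$ is $(2\delta,C\ve)$-flat at $(x',2sr)$ for every $x'\in E\cap B_{csr}(x)$. If $\ve$ is small, Lemma \ref{improve} can be iterated indefinitely, because the losses in $\delta$ form a geometric series. The polynomials converge to a limit $Q_{x'}$ with
\[
|u(y)-Q_{x'}(y)|\le C(sr)^{-\alpha}|y-x'|^{2+\alpha}\qquad(y\in E\cap B_{2sr}(x')).
\]
By the last assertion of the lemma, no open ball disjoint from $E$ has such a point $x'$ on its boundary. Hence $B_{csr/2}(x)\subset E$. The uniform pointwise expansions give the $C^{2,\alpha}$ bound on a smaller ball.
\end{proof}

\section{A Liouville-type theorem for the blow-ups}\label{s4}

We keep the proper ray of $x_0$ fixed and work in normalized time. Constants may depend on this ray. Our aim is to find a quadratic form in $\cS$.

\smallskip

\textbf{The hidden convexity.} For $1<\ell\le b$ and $0\le\tau\le\ell$, let $\cC_\ell^\tau$ be the set of pairs $(K^{[\tau]},\Lambda^{[\tau]})$ such that
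\[
-1/\ell\le K\le\Lambda<\infty,\qquad I+\tau K>0,\qquad\cB_\ell(K)\le\cA(K,\Lambda).
\]
This set describes the supersolutions, seen at time $\tau$. The next lemma is the only place where \textit{(H-source)} is used.

\begin{lem}\label{convex}
There is a continuous function $t^\sharp$, with $1<t^\sharp(\ell)<\ell$, such that $\cC_\ell^\tau$ is convex for $t^\sharp(\ell)\le\tau\le\ell$.
\end{lem}

\begin{proof}
We use the inequality of Busemann and Ball \cite{Bus,Ball} in the following form. If $\Phi$ is log-concave and $N(k)=\int_0^\infty\Phi(s,sk)\,ds$ is finite and positive on a convex set of vectors $k$, then $1/N$ is convex on that set.

We recall its proof. Let $k=\theta_0k_0+\theta_1k_1$ be a convex combination. For $y\in(0,1)$, define $s_i(y)$ by $\int_0^{s_i}\Phi(s,sk_i)\,ds=yN(k_i)$. Put $1/s=\sum\theta_i/s_i$ and $\omega_i=\theta_is/s_i$. Then $\sum\omega_i=1$, $(s,sk)=\sum\omega_i(s_i,s_ik_i)$ and $s'=\sum\omega_i^2s_i'/\theta_i$. Log-concavity and the inequalities between means give
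\[
\Phi(s,sk)\,s'\ge\prod_i\Big(\frac{\omega_iN(k_i)}{\theta_i}\Big)^{\omega_i}\ge\Big(\sum_i\frac{\theta_i}{N(k_i)}\Big)^{-1},
\]
and it remains to integrate in $y$.

Now fix $t\ge1$. We have $I+(t-s)K=(I+tK)(I-sK^{[t]})$, and likewise for $\Lambda$. So
\[
\frac{\cA(K,\Lambda)}{\det(I+tK)}=\int_0^\infty f(t-s)\detp(I-sK^{[t]})\,\mathbf 1_{\{s\Lambda^{[t]}\le1\}}\,ds .
\]
The integrand is a log-concave function of $(s,sK^{[t]},s\Lambda^{[t]})$. Hence $\det(I+tK)/\cA(K,\Lambda)$ is a convex and nondecreasing function of $(K^{[t]},\Lambda^{[t]})$. For $\tau\ge t$, the map $M\mapsto M(I-(\tau-t)M)^{-1}$ is operator convex where $I-(\tau-t)M>0$. The same ratio is therefore a convex function of $(K^{[\tau]},\Lambda^{[\tau]})$.

Finally, let $t_j\in(1,\ell)$ and $\gamma_j>0$ be the nodes and weights of the $n$-point Gauss quadrature for $g\,dt$ on $[1,\ell]$. They depend continuously on $\ell$, and the rule is exact in degree $2n-1\ge n$. Thus $\cB_\ell(K)=\sum\gamma_j\det(I+t_jK)$ when $K\ge-1/\ell$. For $\tau\ge t^\sharp(\ell):=\max t_j$, the ratio $\cB_\ell/\cA$ is then convex in $(K^{[\tau]},\Lambda^{[\tau]})$. The other constraints define a convex set in these variables.
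\end{proof}

For $0\le\tau<\ell<b$, the function $\cH_{\tau-\ell}\cH_\ell v$ is the largest minorant of $\cH_\tau v$ whose Hessian is at least $-1/(\ell-\tau)$. These envelopes are limits of smooth supersolutions.

\begin{lem}\label{env}
Let $v\in\cS$, $1<\ell<b$ and $0\le\tau<\ell$. There are smooth functions $\varphi_j$ and $\Lambda_j$ such that
\[
|\varphi_j-\cH_{\tau-\ell}\cH_\ell v|\le C(1+|\cdot|)/j,\qquad(D^2\varphi_j,\Lambda_j)\in\cC_\ell^\tau\ \text{ everywhere},
\]
and such that a paraboloid of opening $\Lambda_j(y)$ touches $\varphi_j$ from above at each point $y$. Moreover, $\Lambda_j\le\sup\Lambda^{[\tau]}$. If $\ell(x)>\ell$, $\Lambda(x)<\infty$ and $y_j\to x+\tau\nabla v(x)$, then $\liminf\Lambda_j(y_j)\ge\Lambda(x)^{[\tau]}$.
\end{lem}

\begin{proof}
Let $h=\cH_\ell v$, and let $\tilde\Lambda(z)=\Lambda(x(z))^{[\ell]}$, where $x(z)$ is the minimizer of Lemma \ref{blow}(iii). For almost every $z$, the pair $(D^2h(z),\tilde\Lambda(z))$ is in $\cC_\ell^\ell$, and a paraboloid of opening $\tilde\Lambda(z)$ touches $h$ from above at $z$.

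Let $h_j$ and $\tilde\Lambda_j$ be the mollifications of $h$ and $\tilde\Lambda$ at scale $1/j$. The touching property is preserved by averaging. Since $h$ is semiconcave, its pointwise Hessian is locally integrable, and $D^2h_j$ is at most the mollification of this Hessian. By Lemma \ref{convex} and monotonicity, $(D^2h_j,\tilde\Lambda_j)\in\cC_\ell^\ell$ everywhere. In particular, $D^2h_j<1/\ell$.

We also have $h\le|z|^2/2(\ell+a)$ and $|h_j-h|\le C(1+|z|)/j$. Hence $z\mapsto y=z-(\ell-\tau)\nabla h_j(z)$ is a diffeomorphism of $\R^n$. Put $\varphi_j=\cH_{\tau-\ell}h_j$ and $\Lambda_j(y)=\tilde\Lambda_j(z)^{[\tau-\ell]}$. This gives all the assertions but the last.

For the last one, the envelope is squeezed between two paraboloids at $x+\tau\nabla v(x)$, where it has gradient $\nabla v(x)$. The $\varphi_j$ are uniformly semiconvex, so the points $z_j$ corresponding to $y_j$ tend to $z=x+\ell\nabla v(x)$. Since $\ell(x)>\ell$, the point $x$ is the only minimizer for $h(z)$. The minimizers for nearby points therefore tend to $x$, and we conclude by the lower semicontinuity of $\Lambda$.
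\end{proof}

\textbf{Nondegeneracy.} We now show that all the lines of a blow-up enter both bodies to a definite depth. This plays the part of Pogorelov's estimate for the Monge-Amp\`ere equation. The mechanism is different: a line which stops early collects less mass in the target, and we measure this loss against the distance from $v$ to its envelope.

\begin{lem}\label{nondeg}
There are $\ell_0>1$ and $\Lambda_0<\infty$ such that every $v\in\cS$ is $C^{1,1}$, with $-1/\ell_0\le D^2v\le\Lambda_0$.
\end{lem}

\begin{proof}
We change variables to $r=1-1/t$, $m=1-1/\ell$, $H=K+I$ and $M=\Lambda+1$. The masses $\cA$ and $\cB_\ell$ become
\[
A(H,M)=\int_M^\infty\tilde f(r)\detp(r-H)\,dr,\qquad B_m(H)=\int_0^m\tilde g(r)\detp(H-r)\,dr,
\]
where $\tilde f=|t|^{n+2}f$ and $\tilde g=t^{n+2}g$. Put $m_1=1-1/b$. On $[0,m_1]$ we have $c\le\tilde g\le C$. The function $\tilde f$ is supported on $[1+1/a,\infty)$. On this half-line, $\tilde f\le Cr^{-n-2}$ and $\log\tilde f$ is a Lipschitz function of $\log r$.

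We need two estimates, for $m\le H\le M$, $\eta\ge0$ and $0<s\le1$:
\begin{align}
A\big((1+\eta)H,(1+\eta)M\big)&\ge e^{-C\eta}A(H,M),\label{eA}\\
B_{(1-s)m}\big((1+\eta)H\big)&\le(1+\eta/s)^n(1-cs^{n+1})B_m(H).\label{eB}
\end{align}
The first follows by rescaling $r$. For the second, note that $(1+\eta)H-r\le(1+\eta/s)(H-r)$ when $r\le(1-s)m$. Also, $(1-r/m)^n\det H\le\det(H-r)\le\det H$ on $[0,m]$. So the interval $[(1-s)m,m]$ carries at least a fraction $cs^{n+1}$ of $B_m(H)$. The constants do not depend on $m$.

For $v\in\cS$, let $\psi=v+|x|^2/2$ and $\lambda(x)=1-1/\ell(x)$. For $0\le m<m_1$, let $\psi_m$ be the largest minorant of $\psi$ with Hessian at least $m$. Then $\psi_0=\psi$ and $m_1|x|^2/2\le\psi_m\le\psi\le C|x|^2$. For each $x$, $\psi_m(x)$ is concave and nonincreasing in $m$. Define
\[
N(m)=\max\Big\{\frac{\psi(x)}{\psi_m(x)}-1:\ v\in\cS,\ x\ne0\Big\}.
\]
The maximum is attained, by compactness and dilation invariance. The function $N$ is nonnegative, bounded and nondecreasing.

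Suppose that $N=N(m)>0$, and let $v$ and $\bar x$ realize the maximum. Then $\lambda(\bar x)=(1-s)m$ for some $s\in(0,1]$. The function $m'\mapsto\psi(\bar x)-\psi_{m'}(\bar x)$ is convex and vanishes at $\lambda(\bar x)$. Hence, for small $h>0$,
\begin{equation}\label{growth}
N(m+h)\ge N(m)\Big(1+\frac h{sm}\Big).
\end{equation}

We claim that $s^{n+2}\le CN$. Take $\varphi_j$ from Lemma \ref{env}, with $\tau=0$ and $\ell=1/(1-m)$, and let $\chi_j=\varphi_j+|x|^2/2$. The function
\[
\psi-(1+N)\chi_j-\tfrac12Nm\,|x-\bar x|^2
\]
is locally semiconvex, and its global maximum points tend to $\bar x$. By Jensen's lemma \cite[Lemma A.3]{CIL}, after adding a small linear function we find global maximum points $x_j\to\bar x$ at which Lemma \ref{blow}(ii) holds. Put $H=D^2\chi_j(x_j)$ and $M=\Lambda_j(x_j)+1$. Since $m\le H\le M$, the maximum property gives
\[
D^2\psi(x_j)\le(1+2N)H,\qquad\Lambda(x_j)+1\le(1+2N)M .
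\]
By upper semicontinuity, $\lambda(x_j)\le(1-s/2)m$ for large $j$. The equation at $x_j$, together with (\ref{eA}) and (\ref{eB}), now yields
\[
e^{-CN}A(H,M)\le(1+4N/s)^n(1-cs^{n+1})B_m(H).
\]
Since $0<B_m(H)\le A(H,M)$, taking logarithms proves the claim.

If $N$ were positive on all of $(0,m_1)$, the claim and (\ref{growth}) would give
\[
\frac d{dm}N^{1/(n+2)}\ge\frac cm\quad\text{almost everywhere}.
\]
This is impossible for a bounded monotone function, because $1/m$ is not integrable at $0$. So $N(m_0)=0$ for some $m_0>0$, which is the lower bound on $D^2v$.

In Lemma \ref{blow}(ii), the left-hand side is now at least $cm_0^{n+1}$, and the right-hand side is at most $C/(\Lambda(x)+1)$. Thus $\Lambda\le\Lambda_0$ almost everywhere, and everywhere by lower semicontinuity.
\end{proof}

It follows that the lines of a blow-up are exactly the lines $x+t\nabla v(x)$. Hence $E_\infty=\R^n$, and $u_\infty$ is a multiple of $\cH_tv$ for a fixed $t\in(0,1)$. Theorem \ref{flat} thus applies at almost every point of every blow-up. Its estimate passes to all nearby blow-ups, since these are limits of rescalings. Transporting it along the lines, we obtain:
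\begin{equation}\label{C2}
\parbox{0.8\textwidth}{if $v_k\to v$ in $\cS$, $\tau\ge1$ and $I+\tau D^2v_k\ge c>0$, then $\cH_\tau v_k\to\cH_\tau v$ in $C^2$ on a neighbourhood of almost every point.}
\end{equation}

\smallskip

\textbf{A Hopf lemma for the semiconvexity constant.} Fix $v\in\cS$. Let $\ell_*=\inf_x\ell(x)>1$ and choose $\tau\in(t^\sharp(\ell_*),\ell_*)$. Then $w=\cH_\tau v$ is $C^{1,1}$, we have $v=\cH_{-\tau}w$, and the map $x\mapsto z=x+\tau\nabla v(x)$ is bi-Lipschitz. The operators $\cH_{\pm\tau}$ exchange the paraboloids touching $v$ and $w$. So $\Lambda_w(z):=\Lambda(x)^{[\tau]}$ is the least opening of a paraboloid touching $w$ from above at $z$. Likewise, $\ell_w(z):=\ell(x)$ is the largest $\ell\le b$ for which a paraboloid of opening $-1/(\ell-\tau)$ touches $w$ from below at $z$.

Define $F_\ell(K^{[\tau]},\Lambda^{[\tau]})=\cB_\ell(K)-\cA(K,\Lambda)$. The equation becomes
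\begin{equation}\label{eqw}
F_{\ell_w(z)}\big(D^2w(z),\Lambda_w(z)\big)=0\quad\text{almost everywhere}.
\end{equation}
Near any compact set $\{-C\le K\le\Lambda\le\Lambda_0^{[\tau]}\}$, the function $F_\ell(K,\Lambda)$ is Lipschitz and nondecreasing in $(\ell,K,\Lambda)$. It is uniformly elliptic there, thanks to the part of $\cA$ with $t$ close to $0$. Thus, for small $X$ and small $\mu\ge0$,
\begin{equation}\label{ell}
F_\ell(K+X,\Lambda+\mu)\le F_\ell(K,\Lambda)+\mathcal M(X,\mu),
\end{equation}
where $\mathcal M(X,\mu)=C\tr X_+-c\tr X_-+C\mu$.

We consider two cases, each with a number $\kappa_*$ and a family $\cP$ of probability measures.
\begin{itemize}
\item[(a)] If $\ell_*<b$, let $\kappa_*=1/(\ell_*-\tau)$. The family $\cP$ consists of all finitely supported probability measures with mean zero.
\item[(b)] If $\ell_*=b$, fix a unit vector $e$ and let $\kappa_*$ be the essential supremum of $-\partial_{ee}w$. The family $\cP$ consists of the single measure $\frac12(\delta_{he}+\delta_{-he})$, where $0<h\le1$.
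\end{itemize}
In both cases, put
\[
V(z,\kappa)=\sup_{\pi\in\cP}\int\Big(w(z)-w(z+y)-\frac\kappa2|y|^2\Big)d\pi(y),
\]
so that $V(\cdot,\kappa_*)\le0$. In case (a), $w-V(\cdot,\kappa)$ is the largest minorant of $w$ with Hessian at least $-\kappa$.

\begin{lem}\label{hopf}
For every ball $B$ and every $\eta>0$, there is $\eta'>0$ with the following property: if $V(\cdot,\kappa_*-\eta)\le0$ on $B$, then $V(\cdot,\kappa_*-\eta')\le0$ on $B_1$. The same $\eta'$ works for all dilations of $v$ and for all $h$.
\end{lem}

\begin{proof}
Let $z_0$ be the centre of $B$ and $R=|z_0|+2$. For $0<\ve\le\eta$, put
\[
\kappa(z)=\kappa_*-\ve\big(e^{-k|z-z_0|^2}-e^{-kR^2}\big),\qquad\mu(z)=2k\ve\,e^{-k|z-z_0|^2}.
\]
Since $e^s\ge1+s$, a paraboloid of opening $\mu(z)$ touches $\kappa$ from above at $z$, on the whole of $\R^n$. Fix $k$ so large that
\begin{equation}\label{barrier}
\mathcal M\big(D^2\kappa(z),\mu(z)\big)<0\qquad(z\notin B).
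\end{equation}
It suffices to show that $V(z,\kappa(z))\le0$ everywhere, for a small $\ve$ independent of the dilation and of $h$.

Suppose not. This continuous function is nonpositive on $B$ and outside $B_R(z_0)$. So it has a positive maximum at some $\bar z\in B_R(z_0)\setminus B$. Let $\sum\theta_i\delta_{y_i}$ realize the supremum there, and put $s=\frac12\sum\theta_i|y_i|^2>0$. In case (a), such a measure exists and $s\le C$, because $w\ge-|z|^2/2(b-\tau)$ while $\kappa\ge1/(b-\tau)+c$ for small $\ve$. So in both cases $sD^2\kappa$ and $s\mu$ are small enough for (\ref{ell}). The function
\[
Z(z)=w(z)-\sum\theta_iw(z+y_i)-s\kappa(z)
\]
has a global maximum at $\bar z$.

\smallskip
\emph{Case (b).} Subtract $\delta|z-\bar z|^2/2$ from $Z$ and apply Jensen's lemma. We get a global maximum point $z$, arbitrarily close to $\bar z$, such that (\ref{eqw}) holds at $z$ and at $z\pm he$. Let $(K,\Lambda)$ be the average of $(D^2w,\Lambda_w)$ at the two points $z\pm he$. By Lemma \ref{convex}, $F_b(K,\Lambda)\le0$. The maximum property gives
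\begin{equation}\label{max}
D^2w(z)\le K+sD^2\kappa(z)+\delta,\qquad\Lambda_w(z)\le\Lambda+s\mu(z)+\delta .
\end{equation}
By (\ref{eqw}) and (\ref{ell}), $0\le s\,\mathcal M(D^2\kappa(z),\mu(z))+C\delta$. For small $\delta$ this contradicts (\ref{barrier}).

\smallskip
\emph{Case (a).} Let $\ell=\tau+1/\kappa(\bar z)\in(\ell_*,b)$. At the points $\bar z+y_i$, the function $w$ coincides with its largest minorant of Hessian at least $-\kappa(\bar z)$. At $\bar z$ it does not. Hence $\ell_w(\bar z+y_i)\ge\ell$, while $\ell_w<\ell$ near $\bar z$.

Take $\ell'\in(\ell_*,\ell)$; for small $\ve$ we have $t^\sharp(\ell')<\tau$. Let $w'=\cH_{\tau-\ell'}\cH_{\ell'}v$. Let $B'$ be a closed ball around $\bar z$ on which $\kappa\le1/(\ell'-\tau)$. For $z\in B'$, the function $w'$ lies above the largest minorant of $w$ with Hessian at least $-\kappa(z)$. Therefore
\[
Z'(z):=w(z)-\sum\theta_iw'(z+y_i)-s\kappa(z)\le V(z,\kappa(z))\qquad(z\in B'),
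\]
with equality at $\bar z$. So $Z'$ attains its maximum over $B'$ at $\bar z$.

In $Z'$, replace $w'$ by the approximations $\varphi_j$ of Lemma \ref{env}, subtract $\delta|z-\bar z|^2/2$, and apply Jensen's lemma. We obtain maximum points $z_j\to\bar z$ over $B'$ at which (\ref{eqw}) holds. Put
\[
(K,\Lambda)=\sum\theta_i\big(D^2\varphi_j,\Lambda_j\big)(z_j+y_i).
\]
By Lemma \ref{convex}, $F_{\ell'}(K,\Lambda)\le0$. The first inequality of (\ref{max}) holds at $z_j$. We claim that the second one holds up to $o(1)$.

Indeed, $\Lambda_w(z_j)$ is the supremum over $z'$ of
\[
\frac{2\big(w(z')-w(z_j)-\nabla w(z_j)\cdot(z'-z_j)\big)}{|z'-z_j|^2}.
\]
For $z'\in B'$, the maximum property bounds this quotient by $\Lambda+s\mu(z_j)+\delta$. For $z'\notin B'$, the quotient is at most $\Lambda_w(\bar z)+o(1)$, uniformly in $z'$. The global maximum of $Z$ and the last assertion of Lemma \ref{env} give
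\[
\Lambda_w(\bar z)\le\sum\theta_i\Lambda_w(\bar z+y_i)+s\mu(\bar z)\le\Lambda+s\mu(z_j)+o(1).
\]
This proves the claim. Since $\ell_w(z_j)<\ell$, we deduce from (\ref{eqw}) and (\ref{ell}) that
\[
0\le F_\ell\big(D^2w(z_j),\Lambda_w(z_j)\big)\le C(\ell-\ell')+s\,\mathcal M\big(D^2\kappa(\bar z),\mu(\bar z)\big)+C\delta+o(1).
\]
Letting $j\to\infty$, then $\delta\to0$ and $\ell'\to\ell$, we again contradict (\ref{barrier}).
\end{proof}

We can now supply the last ingredient of the proof of Theorem \ref{main}.

\begin{thm}\label{liou}
Assume (H-domains) and (H-source). At every proper ray, some blow-up is a quadratic form on $\R^n$.
\end{thm}

\begin{proof}
For $v\in\cS$ and $w=\cH_\tau v$ as above, consider the dilations $w_k=\rho_k^{-2}w(\rho_k\,\cdot)$ with $\rho_k\to\infty$. Along a subsequence, they converge to $w_\infty=\cH_\tau v_\infty$ for some $v_\infty\in\cS$. By (\ref{C2}), the convergence is $C^2$ near almost every point.

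We first exclude case (a). In that case, the convex functions $w_k+\kappa_*|z|^2/2$ and their limit are at least $c|z|^2$, because $\ell_*<b$. The gradient of the limit is Lipschitz and onto, so its Hessian is positive definite on a set of positive measure. Hence, for large $k$, the functions $w_k+\kappa_*|z|^2/2$ are uniformly convex on a fixed ball. By convexity and quadratic growth, they exceed their tangent plane at any point $z$ of a smaller ball $B$ by $\eta|\cdot-z|^2/2$, on the whole of $\R^n$. Here $\eta>0$ does not depend on $k$. This is the hypothesis of Lemma \ref{hopf}, so $D^2w_k\ge-\kappa_*+\eta'$ on $B_1$. Scaling back and letting $k\to\infty$, we get $D^2w\ge-\kappa_*+\eta'$ on $\R^n$. This contradicts the definition of $\ell_*$.

So $\ell_*=b$ for every $v\in\cS$, and one value of $\tau$ serves for all of $\cS$. Fix a unit vector $e$, and let $\kappa_*$ be as in case (b). Then $\partial_{ee}w_\infty\ge-\kappa_*$. Suppose that the inequality is strict on a set of positive measure. By (\ref{C2}), the hypothesis of Lemma \ref{hopf} then holds for $w_k$ on a fixed ball, for all large $k$ and all small $h$. Letting $h\to0$ and $k\to\infty$ gives $\partial_{ee}w\ge-\kappa_*+\eta'$ on $\R^n$, which contradicts the definition of $\kappa_*$. Hence $\partial_{ee}w_\infty$ is constant.

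This property is preserved by further dilations and limits. We repeat the operation for finitely many vectors $e$ such that the matrices $e\otimes e$ span the symmetric matrices. We reach an element $v\in\cS$ for which $\cH_\tau v$ has constant Hessian. By Lemma \ref{blow}(i), $v$ is a quadratic form, and so is the corresponding blow-up $u_\infty$.
\end{proof}

\end{document}
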